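\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathfrak A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathsf m}
\newcommand{\x}{\mathfrak x}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Subconvex bounds in the $GL(3)$-spectral aspect]{Subconvex bounds for $GL(3)\times GL(2)$ $L$-functions in the $GL(3)$-spectral aspect: below $9/7$, and $5/4$ near the walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Hecke--Maass cusp form for $SL(3,\mathbb Z)$ with Langlands parameters $(it_j)_{j=1}^3$, where $|t_j|\asymp T$, and let $f$ be a fixed holomorphic or Maass Hecke cusp form for $SL(2,\mathbb Z)$. We prove that
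$$L(\phi\times f,1/2)\ll_f T^{9/7-\delta}$$
for an absolute constant $\delta>0$, whatever the spacing of the parameters. If $|t_2-t_3|\ll T^{1-\xi}$, we also obtain the bound $T^{3/2-\xi/2+\epsilon}+T^{5/4+\epsilon}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For an automorphic $L$-function of analytic conductor $C$, the functional equation gives the convexity bound $L(1/2)\ll C^{1/4+\epsilon}$, while the Lindel\"of hypothesis predicts $C^\epsilon$. The subconvexity problem asks for a fixed exponent below $1/4$. In degrees one and two it has been solved in all aspects \cite{MV}.

Let $\phi$ be a Hecke--Maass cusp form for $SL(3,\mathbb Z)$ with Langlands parameters $(it_1,it_2,it_3)$, and put $T=\max|t_j|$ and $T_0=\min|t_j|$. Blomer and Buttcane \cite{BB} proved subconvexity for $L(\phi,1/2)$ when the $t_j$ and their differences all have size $T$. Nelson \cite{N2} removed the condition on the differences, in every degree.

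Let $f$ be a holomorphic or Maass Hecke cusp form for $SL(2,\mathbb Z)$, and consider
$$L(\phi\times f,s)=\sum_{k,n\ge1}\frac{A_\phi(k,n)\lambda_f(n)}{(k^2n)^s}.$$
For fixed $\phi$, subconvex bounds are due to Li \cite{Li}, Munshi \cite{Mu} and, most recently, Han \cite{Han}, among others. When $\phi$ varies and $T_0\asymp T$, the convexity bound is $T^{3/2+\epsilon}$. Kumar, Mallesham and Singh \cite{KMS} showed by the delta method that
\begin{equation}\label{kms}
L(\phi\times f,1/2)\ll T^{3/2-\delta_\xi+\epsilon},\qquad \delta_\xi=\min\{\xi/4,(1-2\xi)/4\},
\end{equation}
if $|t_2-t_3|\asymp T^{1-\xi}$ with $0<\xi<1/2$. Sharma \cite{Sh} obtained a saving of about $1/2000$ in generic position. For groups of general rank see \cite{N1,Ya}. We prove the following two bounds.

\begin{theorem}\label{th1}
There is an absolute constant $\delta>0$ such that, if $T_0\ge T^{1-\delta}$, then
$$L(\phi\times f,1/2)\ll_f T^{9/7-\delta}.$$
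\end{theorem}

\begin{theorem}\label{th2}
For every $\phi$, and every ordering of its parameters,
$$L(\phi\times f,1/2)\ll_{f,\epsilon}T^{5/4+\epsilon}+T^{1+\epsilon}|t_2-t_3|^{1/2}.$$
\end{theorem}

\begin{remark}
Thus \eqref{kms} holds for all $\xi\ge0$ with
$$\delta_\xi=\max\{3/14+\delta,\ \min\{\xi/2,1/4\}\}.$$
The saving in \cite{KMS} is at most $1/12$, and tends to zero at both ends of its range.
\end{remark}

\begin{remark}
One would like to have the exponent $5/4$ for all $\phi$. We obtain it only when two parameters are within $T^{1/2}$ of each other. The constant $\delta$ is very small, and we have not computed it. We prove no subconvex bound for self-dual $\phi$, where the conductor drops.
\end{remark}

\subsection{Main inputs in the proofs}
We estimate Rankin--Selberg periods for $GL(n+1)\times GL(n)$ using microlocalized vectors. These vectors come from Nelson and Venkatesh \cite{NV}. From Nelson \cite{N1,N2} we take their construction in the Kirillov model, the application of Cauchy's inequality on the larger group, the averaging over a centralizer, and the use of Eisenstein series to produce powers of an $L$-function. We use no amplifier. The form on $GL(n+1)$ has nearly coincident parameters, and so lies in a small family. For $n=1$ this is the mechanism behind the Weyl bound of Good and Jutila \cite{Ju}. For Theorem \ref{th2} the form is $\phi$, and for Theorem \ref{th1} it is the Eisenstein series $f\boxplus f$ on $GL(4)$.

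Bounding the off-diagonal terms in absolute value stops at the exponent $9/7$. To find cancellation among them we use the flattening method of Bourgain and Gamburd \cite{BG}. Additive combinatorics was used against a similar barrier in \cite{BD}.

\subsection{Sketch of the proofs}
A parameter $K$ governs the choice of vectors. For $n=2$ the square of the $L$-value is bounded by a diagonal term $T^2K$ and an off-diagonal term $T^3/K$, provided that $K\ge|t_2-t_3|$. This gives Theorem \ref{th2}. For $n=3$ the fourth power is bounded by $K^6+T^9K^{-9/2}$, and the two terms balance at $K=T^{6/7}$.

The second term counts self-intersections of a tube around the $GL(3)$-orbit. In a small ball the pieces of this orbit look like affine subspaces of a symplectic space of dimension $12$. The interaction of two pieces is a matrix coefficient of a unitary operator. Composing these operators gives a random walk on $Sp_6(\R)\ltimes\R^6$, acting through the Weil representation. The walk spreads out, so the matrix coefficients are small on average. This allows $K$ to be a little smaller.

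\subsection{Notations}
We assume that $T$ is large. Implied constants may depend on $f$ and $\epsilon$, and $A\asymp B$ means $A\ll B\ll A$. The letters $c$ and $C$ denote constants, which, like $\epsilon$, may change from line to line. Inclusions between symmetric convex sets are understood up to bounded dilation. A \emph{weight} is a smooth function with bounded derivatives, supported in a fixed compact subset of $(0,\infty)$.

\section{Preliminaries}
\subsection{Background on the Kirillov model}
Let $P_m\subset GL_m(\R)$ be the mirabolic subgroup, $\mathfrak p$ its Lie algebra, and $\mathcal N$ the upper unipotent subgroup. Let $\pi$ be an irreducible generic unitary representation. Its restriction to $P_m$ is the irreducible representation $L^2(\mathcal N\backslash GL_{m-1}(\R),\psi)$ \cite{Ba}. Every smooth compactly supported function in this space is a smooth vector for $\pi$ \cite[Proposition 5]{Ja}.

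A level one cusp form with archimedean Whittaker function $W$ has squared norm $c\|W\|^2\Res_{s=1}L(\pi\times\tilde\pi,s)$. For $\phi$, both this residue and $L(\phi\times\tilde\phi,1+\epsilon)$ are $O(T^\epsilon)$ \cite{XL}.

Let $\Op$ be the symmetrization map on polynomials in $\xi\in M_m(\R)$, normalized by $\Op(\tr Z\xi)=-i\,d\pi(Z)$. Then $p_\pi(x)=\Op(\det(x-\xi))$ is a scalar. Replacing $\phi$ by its dual if necessary, the Harish-Chandra isomorphism and parity give $p_\phi(x)=\prod(x-t_j)+O(1+|x|)$.

\begin{lemma}\label{kir}
(i) Suppose that $p_\pi$ has coefficients $T^{O(1)}$. Let $W$ be $P_m$-smooth and supported where $|\det h|\gg1$. Then $W$ is smooth for $\pi$. For $D\in U(\mathfrak{gl}_m)$ we have $\|DW\|\ll T^{O_D(1)}\sum_u\|uW\|$, where $u$ runs over a finite subset of $U(\mathfrak p)$ depending only on $D$.

(ii) Let $\mathfrak d(\xi)$ be the determinant whose rows are the last rows of $1,\xi,\dots,\xi^{m-1}$. Then $\Op(\mathfrak d)$ is multiplication by $c_m\det h$, for a constant $c_m$.
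\end{lemma}

\begin{proof}
(i) The argument is that of \cite{Ja,N2}. Give $E_{ij}$ the degree $1+i-j$, and divide $U(\mathfrak{gl}_m)$ by the right ideal defining the Whittaker functional. The associated graded ring consists of the polynomials on Hessenberg matrices. It is generated by the entries of the upper left block and the coefficients of the characteristic polynomial. By induction on the degree, $(DW)(1)=(u_DW)(1)$ for all smooth $W$, where $u_D\in U(\mathfrak p)$ has coefficients $T^{O_D(1)}$. Translating by $h$, we get
$$|DW(h)|\ll (T+\|h\|+\|h^{-1}\|)^{O_D(1)}\sum_u|uW(h)|.$$
Write $h=ak$ in Iwasawa coordinates. Multiplication by $a_i/a_{i+1}$ or by $a_{m-1}$ is dominated by derivatives along $\mathfrak p$. Where $|\det h|\gg1$, these quantities control $\|h^{\pm1}\|$ polynomially. This proves the bound for compactly supported $W$. Smooth truncation in $a$ gives the general case.

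(ii) The polynomial $\mathfrak d$ depends only on $\xi|_{\mathfrak p}$, and transforms under $P_m$ by the determinant. So $(\det h)^{-1}\Op(\mathfrak d)$ is a differential operator commuting with $P_m$. By Schur's lemma it is a scalar.
\end{proof}

\subsection{Localized vectors}
Given $\tau\in M_m(\R)$, put $\tau(Z)=\tr\tau Z$ and $\hat Z=-i\,d\pi(Z)-\tau(Z)$. A \emph{word} in a set $\mathfrak B$ of matrices is a product of operators $\hat Z$ with $Z\in\mathfrak B$. A vector $W$, depending on $T$, is \emph{localized} for $\mathfrak B$ if $\|DW\|\ll1$ for every word $D$, with a constant depending on the length of $D$.

For a list $Z_1,\dots,Z_d$, put $g_u=\prod\exp(u_aZ_a)$ and $\chi(u)=\exp(i\sum u_a\tau(Z_a))$. The Dirac mass on $\R$ equals $k_0+k_1^{(4)}$ for some $k_0,k_1\in C_c^2(-c,c)$. Using this in each variable, we obtain
\begin{equation}\label{rep}
W=\sum_D\int k_D(u)\overline{\chi(u)}\,\pi(g_u)DW\,du.
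\end{equation}
Here $D$ runs over finitely many words, and the $k_D$ are fixed $C^2$ functions of small support.

We call the list a \emph{frame} if it is a basis of a Lie algebra, with bounded structure constants and $\tau([Z_a,Z_b])\ll1$. The operators $\hat Z_a$ and $1$ then have bounded structure constants. Hence, in the coordinates $u$ and after removal of the factor $\chi$, the corresponding left and right derivatives have uniformly smooth coefficients. The same holds for the density of Haar measure.

From now on $T^{1/2}\le K\le T$ and $\varrho=K^{-1/2}$.

\begin{lemma}\label{loc}
Let $\pi$ be as in Lemma \ref{kir}, with trivial central character, and let $\tr\tau=0$. Suppose that, after a change of basis of polynomial size, $\tau=\lambda_0+K\theta B^{-1}$, where $\theta,B\ll1$ and $B^{-1}\ll T^{O(1)}$. Let $\mathfrak B=\{BZ+t: Z\ll1,\ t\in[-1,1]\}$. Let $\mathfrak Z$ be the set of bounded combinations of $1$ and the coefficients of the polynomial $B\adj(zB-\theta)$. Assume that $\mathfrak B\subset(\mathfrak B\cap\mathfrak p)+\mathfrak Z$, and that
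$$K^{-m}\det B\cdot p_\pi(\lambda_0+Kz)=\det(zB-\theta)+O(1/K)\qquad(z\ll1).$$
If $W$ is localized for $\varrho(\mathfrak B\cap\mathfrak p)$ and supported where $|\det h|\gg1$, then $W$ is localized for $\varrho\mathfrak B+\mathfrak Z$.
\end{lemma}

\begin{proof}
The set $\varrho\mathfrak B$ is spanned by a frame, which we choose to contain a frame for $\varrho(\mathfrak B\cap\mathfrak p)$. Call the remaining letters \emph{outer}. Substitute $\xi=\tau+K^{1/2}\xi'B^{-1}$ in $\det(\lambda_0+Kz-\xi)$, and expand:
$$\det(zB-\theta-\varrho\xi')=\det(zB-\theta)-\varrho\tr(\adj(zB-\theta)\xi')+\varrho^2q(\xi').$$
The polynomial $q$ has bounded coefficients. It is affine along $\mathfrak p^\perp$, since $\mathfrak p^\perp$ consists of matrices of rank at most one. Apply $\Op$. We find that, for $Y\in\mathfrak Z$, the operator $\hat Y$ is a bounded combination of words in $\varrho\mathfrak B$ with at most one outer letter.

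Consequently a word with $j\ge1$ outer letters is a bounded combination of words with fewer outer letters, plus $\varrho$ times a bounded combination of words with at most $j$. Moving outer letters to the left and using Lemma \ref{kir}, we have $\|DW\|\ll T^{C_j}$ for the latter words, where $C_j$ does not depend on the length of $D$. We iterate $O(C_j)$ times and use induction on $j$. This gives localization for $\varrho\mathfrak B$, and the expression for $\hat Y$ gives the rest.
\end{proof}

\subsection{Lattice points}
Let $n\in\{2,3\}$. Let $\Psi$ be a level one cusp form in the representation of $f$ or of $\phi$. Suppose that its Whittaker function $W'$ has norm $O(1)$ and Sobolev norms $T^{O(1)}$. Let $\mu$ be the measure $|\Psi|^2dh$ on the part of $GL_n(\mathbb Z)\backslash GL_n(\R)$ where $|\det h|\asymp1/N$. It has mass $O(T^\epsilon)$.

For parallelepipeds $C$ of columns and $C'$ of rows, not necessarily centred at $0$, let $n_C(h)$ and $n_{C'}(h)$ count the non-zero integer vectors with $h^{-1}v\in C$ and $wh\in C'$ respectively. All sizes lie between $T^{-O(1)}$ and $T^{O(1)}$.

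\begin{lemma}\label{lat}
Put $\nu=\vol C/N$ and $\nu'=N\vol C'$. Then
$$\int n_C\,d\mu\ll T^\epsilon\nu,\qquad\int n_{C'}\,d\mu\ll T^\epsilon\nu',\qquad\int n_Cn_{C'}\,d\mu\ll T^\epsilon(1+\nu\nu').$$
\end{lemma}

\begin{proof}
By Rankin--Selberg unfolding, the primitive $w$ contribute to the second integral
$$\ll T^\epsilon\int_{\mathcal N\backslash GL_n(\R)}|W'(h)|^21_{C'}(e_nh)(N|\det h|)^{1+\epsilon}dh\ll T^{O(\epsilon)}N\int_{C'}|w|^{n\epsilon}dw.$$
Here we integrated first over $P_n$, using the invariance of the Kirillov norm and, for the factor $|\det|^\epsilon$, H\"older's inequality. The sum over imprimitive vectors converges. The first bound follows on passing to the dual form.

Let $\lambda_1$ be the first minimum of $h^{-1}\mathbb Z^n$ for $C-C$, and let $\lambda_1^*$ be that of the dual lattice for the polar body. Applying the last display to dyadic dilates, we get
$$\|1/\lambda_1\|_{L^n(\mu)}\ll T^\epsilon\nu^{1/n},\qquad\|1/\lambda_1^*\|_{L^n(\mu)}\ll T^\epsilon\nu^{-1/n}.$$
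Since $n\le3$, the theorems of Minkowski and Mahler give $n_C\ll1_{n_C\ge1}+\nu+1/\lambda_1+\nu/\lambda_1^*$. If $\nu\ge1$, then $n_C$ is therefore at most $O(\nu)$ plus a function of $L^n$-norm $O(T^\epsilon\nu^{1-1/n})$. If $\nu\le1$, interpolation between $L^1$ and $L^n$ gives $\|n_C\|_{n/(n-1)}\ll T^\epsilon\nu^{1-1/n}$, and also $\|n_C\|_2\ll T^\epsilon$. The same holds for $C'$. H\"older's inequality gives the third bound.
\end{proof}

\subsection{A flattening lemma}
Let $\mathsf G=Sp_6(\R)\ltimes\R^6\subset SL_7(\R)$. This group is perfect and unimodular, of dimension $27$. Let $B_u$ be the ball of radius $u$ about $1$ for a left-invariant metric. Let $\mu_u$ be the right convolution of a measure $\mu$ with the uniform probability measure on $B_u$. Given a small $\eta>0$, call $\mu$ \emph{$\beta$-admissible} if it has mass at most $1$, is supported where $\|g\|\le\eta^{-\beta}$, and satisfies $\mu(gB_\eta)\le\eta^{27-\beta}$ for all $g$.

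\begin{lemma}\label{flat}
There are an even integer $k$ and $\beta_0>0$ such that, for small $\eta$ and $\beta_0$-admissible measures $\mu^1,\dots,\mu^k$, we have $\|(\mu^1*\dots*\mu^k)_{\eta^{20}}\|_2\le\eta^{-1}$.
\end{lemma}

\begin{proof}
We follow \cite{BG}, with the Solovay--Kitaev commutator argument in place of a product theorem. Put $u=\eta^{20}$. We claim that there is $\beta>0$ with the following property: if $\mu,\mu'$ are $\beta$-admissible and $\|\mu_u\|_2,\|\mu'_u\|_2\le L$, where $L\ge\eta^{-1}$, then $\|(\mu*\mu')_u\|_2\le\eta^\beta L$. Since $\mu*\mu'$ is $2\beta$-admissible, the lemma follows by a bounded number of doublings.

Suppose that the claim fails along a sequence $\beta,\eta\to0$. Write $\lessapprox$ for inequalities up to factors $\eta^{-o(1)}$. We have $(\mu*\mu')_u\lessapprox\mu_u*\mu'_{u'}$ for some $u\le u'\lessapprox u$. By dyadic decomposition there are sets $A=\{\mu_u>s\}$ and $A'=\{\mu'_{u'}>s'\}$ with $ss'\|1_A*1_{A'}\|_2\gtrapprox L$. Young's inequality forces $s|A|\approx1$ and $|A|\approx|A'|\approx L^{-2}$. By the Balog--Szemer\'edi--Gowers theorem for unimodular groups \cite[Section 5]{Tao}, there are a symmetric set $\mathsf H$ and $g\in\mathsf G$ such that $|A\cap g\mathsf H|\gtrapprox|A|$, and $|\mathsf H^j|\lessapprox|A|$ for every fixed $j$.

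Say that $\mathsf H$ is \emph{full at scale $v$} if a fixed power of it contains $\gtrapprox v^{-27}$ points of a bounded ball which are $v$-separated. By admissibility, $\mathsf H$ is full at scale $\eta$. Put $\epsilon_1=\eta^{1/2}$. By pigeonholing, a power of $\mathsf H$ contains $a_1,\dots,a_{27}\in B_{\epsilon_1}$ such that the vectors $\epsilon_1^{-1}\log a_i$ have determinant $\gtrapprox1$. If $\mathsf H$ is full at a scale $v\le\eta$, then a power also contains $\gtrapprox\epsilon_1^{-27}$ points $b\in B_{v/\epsilon_1}$ which are $v$-separated. Now
$$\log\prod_i[a_i,b_i]=\sum_i[\log a_i,\log b_i]+O(v\epsilon_1).$$
Since $\mathsf G$ is perfect, the sum is a surjective linear function of the $\log b_i$, with singular values $\approx\epsilon_1$. So these products include $\gtrapprox\epsilon_1^{-27}$ points of $B_{O(v)}$ which are $v\epsilon_1$-separated. Hence $\mathsf H$ is full at scale $v\epsilon_1$, and by induction at scale $u$.

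Finally, $A$ is covered by $O(s^{-1}u^{-27})\approx|A|u^{-27}$ balls of radius $u$. Therefore $|\mathsf H^2\cap B_{2u}|\gtrapprox u^{27}$. It follows that $1\lessapprox|\mathsf H^j|\lessapprox L^{-2}$ for some fixed $j$, a contradiction.
\end{proof}

\section{Set up}
Let $G=GL_{n+1}(\R)$ and $H=GL_n(\R)$. We consider representations $\Pi$ of $G$ and $\sigma$ of $H$, together with real monic polynomials $p$ and $r$, in two cases. We put $E=\R[x]/(p)$.

\smallskip\noindent\textbf{Case A} ($n=3$). Here $\sigma$ is the representation of $\phi$, and $\Pi=f|\cdot|^{is}\boxplus f|\cdot|^{-is}$ with $s$ real and $|s|\le\log T$. Take $p=x^4$, $r=\prod(x-t_j)$, $\lambda_0=0$, $\nu=x^3$ and $\mathcal F=K^6$. Define $K$ by
\begin{equation}\label{Kdef}
|r(0)|K^{-7/2}=\m,\qquad\text{where }(T/T_0)^8\le\m\le T^{10^{-4}}.
\end{equation}
Give $E$ the maximum norm in the basis $(x/K)^k$.

\smallskip\noindent\textbf{Case B} ($n=2$). Here $\Pi$ is the representation of $\phi$, $\sigma$ is that of $f$, and $K=\max(T^{1/2},|t_2-t_3|)$. By the convexity bound we may assume that $Q=T/K$ is large. Then $t_1$, $t_*=-t_1/2$ and $d_0=(t_2-t_3)^2/4$ are real, and $|t_1|\asymp T$. Take
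$$p=(x-t_1)((x-t_*)^2-d_0),\quad r=x^2,\quad\lambda_0=t_1,\quad\nu=(x-t_1)(x-t_*),\quad\mathcal F=T^2K.$$
Let $\mathbf e_1\in E$ be the idempotent at $t_1$, and put $\mathbf e_2=1-\mathbf e_1$ and $\mathbf e_3=\mathbf e_2(x-t_*)/K$. Give $E$ the maximum norm in this basis.

\subsection{A polynomial model}
In both cases $\|\alpha\beta\|\ll\|\alpha\|\|\beta\|$ and $\|r\|\|r^{-1}\|\ll1$. Identify $E$ with $\R^{n+1}$ through the basis $1,x,\dots,x^{n-1},r$, and measure volumes in this basis. The last coordinate $w_0$ is the coefficient of $x^n$. The group $H$ fixes $r$ and acts on $E'=\ker w_0$, which we identify with $\R[x]/(r)$.

Let $\tau$ be multiplication by $x$ on $E$. Its upper left block $A$ is multiplication by $x$ on $\R[x]/(r)$. Put
$$\langle U,V\rangle=w_0(UV/r)=\sum_{p(t)=0}\Res_{x=t}\frac{UV}{rp},$$
and let $\dagger$ denote the adjoint. We have $w_0=\langle r,\cdot\rangle$, and $\tau$ and $A$ are self-adjoint. The Gram determinant on $E'$ is $\pm1/\mathcal C$, where $\mathcal C=|\Res(p,r)|$ is the absolute value of the resultant. Thus $\mathcal C=r(0)^4$ in Case A, and $\mathcal C\asymp T^6$ in Case B. We use the following convex sets:
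\begin{itemize}
\item $\mathcal O$ is the unit ball of $E$, acting by multiplication;
\item $\A=\{Z:\|Z\|,\|Z^\dagger\|\le1\}$ and $\A_H=\A\cap\mathfrak h$;
\item $\Y=\{y\in E':\|y/r\|\le1\}$;
\item $\mathfrak z\subset\mathfrak h$ is the box spanned by $Y_k=K^k(A-\lambda_0)^{-k}$, $1\le k\le n$.
\end{itemize}
We have $\vol\mathcal O\asymp1/\mathcal F$. The volume of $\Y$ is $\asymp|r(0)/K|^3$ in Case A, and $\asymp T^3$ in Case B.

For $y\in\Y$, the map $Z_y=y\langle\nu,\cdot\rangle$ lies in $\A\cap\mathfrak p$ and sends $r$ to $y$. Indeed $w_0(\nu\alpha)\ll1$ and $\|\nu/r\|\,|w_0(y\alpha)|\ll1$ for $\alpha\in\mathcal O$. Given $Z\in\A$, we may subtract $Z^\dagger r/r\in\mathcal O$, and then some $Z_y$, to land in $\mathfrak h$. Hence
\begin{equation}\label{dec}
\A=\mathcal O\oplus Z_\Y\oplus\A_H,\qquad\mathbf v:=\frac{\vol(\mathcal O+\varrho\A)}{\vol(\varrho\A_H)}\asymp\frac{\vol(\varrho\Y)}{\mathcal F}.
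\end{equation}
The set $\mathcal O+\varrho\A$ is spanned by a frame.

\subsection{Test vectors}
\begin{lemma}\label{test}
There are $W'\in\sigma$, localized for $\varrho\A_H+\mathfrak z$, and $W\in\Pi$, localized for $\varrho\A+\mathcal O$, with the following property. For a constant $c>0$ and every weight $\Phi$, there is a weight $\Phi_1$ such that
$$\int_{\mathcal N\backslash H}W(h)\overline{W'(h)}\,\Phi\Big(\frac{ct}{|\det h|}\Big)dh=\frac{\Phi(t)+\varrho\,\Phi_1(t)}{\vol(\varrho\Y)^{1/2}}.$$
In Case A, the restriction of $W$ to $H$ does not depend on $s$.
\end{lemma}

\begin{proof}
\emph{Step 1: the vector $W'$.} Put $\lambda=(x-\lambda_0)/K$. Use the basis $u,\lambda u,\dots,\lambda^{n-1}u$ of $\R[x]/(r)$, where $u=\lambda$ in Case A and $u=T(x-t_*)$ in Case B. Let $B=\mathrm{diag}(1,\dots,1,K^n/|r(\lambda_0)|)$. Then $A=\lambda_0+K\theta B^{-1}$, where $\theta$ is a bounded companion matrix of determinant $\pm1$. The last row of $\adj(zB-\theta)$ is $(1,z,\dots,z^{n-1})$, so the hypotheses of Lemma \ref{loc} hold. Expanding $B\adj(zB-\theta)/\det(zB-\theta)$ at $z=0$, we see that $\mathfrak z\subset\mathfrak Z$.

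In this basis, realize the Kirillov model with the character $\exp(iK\sum n_{k,k+1})$. On lower triangular matrices $b$, let $W'$ be $|\det b|^{i\lambda_0}$ times a bump function of width $\varrho$ at $b=1$, normalized to have norm $1$. Its phase has differential $A|_{\mathfrak p}$ at $1$. Apart from the character $|\det|^{i\lambda_0}$, its higher derivatives are $O(K)$. So $W'$ is localized for $\varrho(\mathfrak B\cap\mathfrak p)$, and hence for $\varrho\mathfrak B+\mathfrak z$.

We check that $\A_H\subset\mathfrak B$. Let $Z\in\A_H$. In Case A, $Z\lambda^k$ is a bounded combination of $1,\lambda,\lambda^2$, and $1\equiv O(1)\lambda+O(K^3/r(0))\lambda^3$ modulo $r$, which suffices. In Case B put $\bar\nu=\nu-r$. Then $u$ and $\bar\nu$ span $\Y$, and $Z\bar\nu,Z^\dagger\bar\nu\in Q^{-1}\Y$. The form is bounded on $\Y$, and the residue formula gives
$$\langle\bar\nu,\bar\nu\rangle=-1+O(Q^{-2}),\qquad\langle u,\bar\nu\rangle\ll Q^{-2}.$$
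So the $\bar\nu$-component of $Zu$ is $O(1/Q)$. Since $\lambda u=Q\bar\nu$, the matrix of $Z$ is bounded, with lower left entry $O(Q^{-2})$. Such a matrix lies in $\mathfrak B$.

\emph{Step 2: induction to $P_{n+1}$.} For $F_0\in L^2(\R^n,\sigma)$, put $W_1(h)=|\det h|^{1/2}F_0(e_nh)(h)$. This defines an isometry into the Kirillov model of $\Pi$. Let $F$ be the Fourier transform of $F_0$. Then $P_{n+1}$ acts on $F$ as the affine group acts on $\sigma$-valued half-densities on $E'$. Moreover
$$\ell(W_1):=\int_{\mathcal N\backslash H} W_1\overline{W'}\,|\det h|^{1/2}dh=\langle F(0),W'\rangle_\sigma.$$
By \eqref{rep} along $\varrho Z_\Y$ and Cauchy's inequality, $\ell\ll\vol(\varrho\Y)^{-1/2}$ on vectors localized for $\varrho(\A\cap\mathfrak p)$.

We now choose $W_1$. Form $g_u$ from a basis of $\varrho Z_\Y$, let $\chi_0$ be a fixed small bump function with $\chi_0(0)=1$, and prescribe
$$(g_u^{-1}F)(0)=\vol(\varrho\Y)^{-1/2}\chi_0(u)\overline{\chi(u)}\,W',$$
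with $F=0$ elsewhere. Complete the basis by $\varrho\A_H$ to a frame for $\mathfrak p$. In the resulting coordinates, the function $g\mapsto(g^{-1}F)(0)$, with its phase removed, has all derivatives $O(\vol(\varrho\Y)^{-1/2})$, because $W'$ is localized. So $W_1$ is localized for $\varrho(\A\cap\mathfrak p)$, and $\ell(W_1)=\vol(\varrho\Y)^{-1/2}$.

\emph{Step 3: the vector $W$.} We put $\tau$ in the form required by Lemma \ref{loc}. In Case A, use the basis $(x/K)^k$ and $B=1$. In Case B, use the basis $Q\mathbf e_1,\mathbf e_2,\mathbf e_3$, the centre $t_*$, and
$$B=\mathrm{diag}(1/Q,1,1),\qquad\theta=\mathrm{diag}\Big(\frac{t_1-t_*}T,\begin{pmatrix}0&d_0/K^2\\1&0\end{pmatrix}\Big).$$
In this basis $w_0\ll1/(KT)$, and $\A$ consists of the bounded matrices with $Z_{12},Z_{13}\ll1/Q$. In both cases $\mathfrak B=\A$ and $\mathfrak Z=\mathcal O$. The hypotheses of Lemma \ref{loc} follow from \eqref{dec} and the choice of $p$.

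In the standard basis $\mathfrak d(\tau)=\pm1$. Also $\mathfrak d(\tau+K\xi'B^{-1})\ll1$ for $\xi'\ll1$. This is clear in Case A. In Case B, use the new basis and the rows $w_0(\xi-t_*)^k$. For $k=1,2$ they have size $K^{k-1}T^{-1}(Q^k,Q^{k-1},Q^{k-1})$. Their determinant together with $w_0$ is therefore $O(Q^2/T^3)$, which is the volume of the new basis. By Lemma \ref{kir}(ii), $\varrho^{-1}(c_{n+1}\det h\mp1)W_1$ is localized for $\varrho(\A\cap\mathfrak p)$. In particular $c_{n+1}\neq0$.

Multiplication by a smooth function $g(\det h)$, with all $(t\,d/dt)^jg$ bounded, preserves this localization. Hence
$$\ell(g(\det h)W_1)=\big(g(\pm1/c_{n+1})+O(\varrho)\big)\,\ell(W_1).$$
Take $W=g_0(\det h)|\det h|^{1/2}W_1$, where $g_0\in C_c^\infty(\R^\times)$ equals $1$ at $\pm1/c_{n+1}$. Lemma \ref{loc} gives the localization of $W$. The last display, applied also to the derivatives in $t$, gives the stated formula.
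\end{proof}

\section{An application of Cauchy's inequality}
Let $\Psi$ be the cusp form attached to $W'$. In Case B, let $\varphi$ be the cusp form attached to $W$, and write $L(\phi\times f,z)=\sum a(k)k^{-z}$.

In Case A, put $\mathcal L(z)=L(\tilde\phi\times f,1/2+z)$. Given $t>0$, define $a(k)$ by
\begin{equation}\label{ak}
\sum_k\frac{a(k)}{k^{1/2+z}}=\int_{|s|\le\log T}se^{-2s^2}t^{is}\mathcal L(z+is)\mathcal L(z-is)\,ds.
\end{equation}
Let $\mathrm{Eis}_s$ be the Eisenstein series in $\Pi$, spherical at all primes, whose archimedean Jacquet integral is $W$. Its global Whittaker function carries the factor $1/L(f\times f,1+2is)$. We put
$$\varphi=\int_{|s|\le\log T}se^{-2s^2}t^{is}L(f\times f,1+2is)\,\mathrm{Eis}_s\,ds.$$
The factor $s$ cancels the pole. The Jacquet integral is a constant multiple of an isometry \cite[Appendix A]{FLO}. So Langlands' formula for the norm of a wave packet \cite{MW} gives $\|D\varphi\|\ll1$ for every word $D$ in $\varrho\A+\mathcal O$. In Case B we have $\|D\varphi\|\ll T^\epsilon$.

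For a weight $\Phi$ and $1\le N\le T^{O(1)}$, put
$$S(N)=\sum_k\frac{a(k)}{\sqrt k}\Phi\Big(\frac kN\Big),\qquad\Psi_N(h)=\Psi(h)\overline{\Phi}\Big(\frac c{N|\det h|}\Big).$$
In both cases the constant term of $\varphi$ along the parabolic of type $(n,1)$ vanishes, and $\Psi$ is cuspidal. So the Rankin--Selberg integral unfolds as usual. It converges absolutely because $\det h$ is localized. By Lemma \ref{test},
\begin{equation}\label{per}
\int_{GL_n(\mathbb Z)\backslash H}\varphi\,\overline{\Psi_N}\,dh=c\,\frac{S(N)+\varrho S_1(N)}{\vol(\varrho\Y)^{1/2}},
\end{equation}
where $c\ne0$ and $S_1$ is formed with $\Phi_1$.

Let $\Gamma\subset GL_{n+1}(\mathbb Z)$ be the principal congruence subgroup of level $3$, and let $\Gamma_H=\Gamma\cap H$. Apply \eqref{rep} to $\varphi$ with a frame for $\mathcal O+\varrho\A$. The integration is over a set $\Omega\subset G$. Put
$$\Theta_0(g)=\frac1{\vol(\varrho\A_H)}\int_H\Psi_N(h)F(h^{-1}g)\,dh,\qquad\Theta(g)=\sum_{\gamma\in\Gamma_H\backslash\Gamma}\Theta_0(\gamma g),$$
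where $F(g_u)$ is $k_D(u)\chi(u)$ divided by the normalized Haar density. The left side of \eqref{per} is a bounded combination of terms $\mathbf v^{-1}\int_{\Gamma\backslash G}D\varphi\cdot\overline\Theta$. We apply Cauchy's inequality, and then treat $S_1$ in the same way. After a bounded number of steps we reach
\begin{equation}\label{cauchy}
|S(N)|^2\ll T^\epsilon\big(1+\mathcal F\,\mathbf v^{-1}\sup\|\Theta\|^2\big).
\end{equation}
The supremum is over boundedly many weights and words.

\subsection{Reduction to counting}
Attach to a coset $gH$ the pair $(U,V)=(gr,(g^{-1})^\dagger r)$, so that $\langle U,V\rangle=1$. For $\gamma\in\Gamma$, this pair corresponds to the last column $v$ of $\gamma$ and the last row $w$ of $\gamma^{-1}$. Their last entries are non-zero, being $1$ modulo $3$.

Let $\T(\varrho')$ be the set of pairs $(U,V)=(r\alpha,r\beta)$ such that
$$\langle U,V\rangle=1,\quad\|\alpha-1\|,\|\beta-1\|\le c,\quad\|\alpha\beta-1\|\ll\varrho',\quad|w_0(U)|,|w_0(V)|\ge1,$$
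where $c$ is small. If $h^{-1}\gamma\in\Omega\Omega^{-1}H$, then its pair lies in $\T(\varrho)$. For a set $\T$ of pairs, put
$$\M(\T)=\max_D\int_{\Gamma_H\backslash H,\ |\det h|\asymp1/N}|D\Psi(h)|^2\,\#\{\gamma\in\Gamma/\Gamma_H:h^{-1}\gamma H\in\T\}\,dh,$$
where $D$ runs over words of bounded length in $\varrho\A_H+\mathfrak z$.

Define $\Theta^*$ like $\Theta_0$, with $F$ replaced by $1_\Omega$ and $\Psi_N$ replaced by $|\Psi_N|+\sum|\hat Z\Psi_N|$. Here $Z$ runs over bases of $\varrho\A_H$ and $\mathfrak z$. Then $D\Theta_0\ll\Theta^*$ for words $D$ of length at most two.

Suppose that $\mathcal R(g)$ is a set of pairs of cosets $(\gamma,\gamma')$, and that $h^{-1}\gamma\gamma'^{-1}H\in\T$ whenever $(\gamma,\gamma')\in\mathcal R(g)$ and $\gamma g\in h\Omega$. We have $H\cap\Omega\Omega^{-1}\subset\exp(C\varrho\A_H)$ by \eqref{dec}. So Cauchy's inequality in $h$ and unfolding give
\begin{equation}\label{schur}
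\int_{\Gamma\backslash G}\sum_{(\gamma,\gamma')\in\mathcal R(g)}\Theta^*(\gamma g)^2\,dg\ll\mathbf v\,\M(\T).
\end{equation}
In particular $\|\Theta\|^2\ll\mathbf v\,\M(\T(\varrho))$.

\section{Estimates for the counting problem}
\subsection{Averaging over the centralizer}
Let $\T\subset\T(\varrho')$, and let $v',w'\in\mathbb Z^n$ consist of the first $n$ entries of $v,w$. If $v'=0$, then $U=r$ and $V-r\in\varrho'\Y$, and similarly if $w'=0$. By Lemma \ref{lat}, these terms contribute
\begin{equation}\label{deg}
\ll T^\epsilon\big(1+\vol(\varrho'\Y)(N^{-1}+N\mathcal C^{-1})\big).
\end{equation}

For the other terms, let $\T^\sharp=\{(\mu U,V/\mu):(U,V)\in\T,\ 1/2\le\mu\le2\}$. Let $\mathcal Z\subset[-c,c]^{n-1}$ be a box centred at $0$, possibly reduced to a point, and write $z=1+\sum_{k<n}\zeta_kY_k$. For $\mathbf a,\mathbf b\in E'$ put
$$\mathcal I(\mathbf a,\mathbf b)=\operatorname*{avg}_{\zeta\in\mathcal Z}\int_{\R^\times}1_{\T^\sharp}\Big(z\mathbf a+sr,\ z^{-1}\mathbf b+\frac{1-\langle\mathbf a,\mathbf b\rangle}s\,r\Big)\frac{ds}{|s|}.$$
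We always have $\mathcal I\ll\log T$.

\begin{lemma}\label{box}
Suppose that $\mathcal I\le\sum_ic_i1_{C_i\times C_i'}$ for parallelepipeds $C_i,C_i'\subset E'$. Then the terms with $v',w'\neq0$ contribute to $\M(\T)$ at most $O(T^\epsilon)$ times
$$\sum_ic_i\big(1+\vol C_i\vol C_i'/\mathcal C\big).$$
We call this sum the \emph{cost}.
\end{lemma}

\begin{proof}
By Sobolev's inequality, $|D\Psi(h)|^2\ll\sum_{D'}\operatorname{avg}_\zeta|D'D\Psi(hz)|^2$, where $D'$ runs over boundedly many words in $\mathfrak z$. We move $z$ into the count, and average also over a dyadic interval of the centre of $H$. Given $v'$ and $w'$, there are $O(T^\epsilon)$ choices of the last entries, because their product is $1-w'v'\ne0$. What remains is the sum of $\mathcal I(h^{-1}v',w'h)$ over $v',w'$, and Lemma \ref{lat} applies.
\end{proof}

To estimate $\mathcal I$, we change variables to
$$e=UV/r-r\in E'.$$
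An element $Y\in\R[x]/(r)\subset\mathfrak h$ moves the pair with velocity $(\dot U,\dot V)=(YU,-YV)$, reduced modulo $r$. Then $\dot e=(\dot UV+U\dot V)/r$, and
\begin{equation}\label{jac}
\det(Y\mapsto\dot e)=\pm\Res(U,V).
\end{equation}
To see this, compose the Sylvester map $(\dot U,\dot V)\mapsto\dot UV+U\dot V$ with $(Y,Y')\mapsto(YU,(Y'-Y)V)$, and take quotient and remainder modulo $r$. The remainder is $Y'UV$. So the composite is block triangular, and the factor $\Res(r,UV)$ cancels.

The map $(\zeta,s)\mapsto e$ is rational of bounded degree. By B\'ezout's theorem it has bounded multiplicity where it is non-degenerate. The same is true when some variables are fixed and some coordinates are dropped.

\subsection{The count in Case B}
\begin{lemma}\label{countB}
In Case B, $\M(\T(\varrho))\ll T^\epsilon$ for $\mathcal F\le N\le T^{3+\epsilon}$.
\end{lemma}

\begin{proof}
Since $\vol(\varrho\Y)\asymp T^3/K\le\mathcal F$, the bound \eqref{deg} is $O(T^\epsilon)$. Use the variable $x/T$, and divide all polynomials by $T^2$. The unit square of $E'$ then has volume $\asymp\mathcal C^{1/2}$. We have $e\ll\varrho$ and
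$$U=r+s_1\nu+O(c),\qquad V=r+s_2\nu+O(c),\qquad s_1,s_2\ll cQ,$$
with the error terms in $E'$. Split dyadically according to $\max|s_i|\asymp S$. The range $S\le1$ costs $O(\log T)$.

Let $S\ge1$. The equation $\langle U,V\rangle=1$, with $\langle\nu,\nu\rangle\ll Q^{-2}$, gives $s_1+s_2\ll cS$. Hence $s_1V-s_2U=(s_1-s_2)(r+O(c))$, and
$$|\Res(U,V)|\asymp|\Res(s_1\nu+O(c),\,r+O(c))|\asymp S^2.$$
Take $\mathcal Z=[-c,c]$. The elements $1$ and $z^{-1}Y_1$ span an area $\asymp1/Q$, so \eqref{jac} gives $\mathcal I\ll Q\varrho^2/S^2$. The vectors $\mathbf a$ and $\mathbf b$ lie in a rectangle of sides $O(S)$ and $O(1)$, because $z=1+O(1/Q)$. So the cost is $O(Q\varrho^2)=O(T/K^2)=O(1)$.
\end{proof}

\subsection{The count in Case A}
For $y\in\R^3$ put $|y|=\max|y_k|^{1/k}$ and
$$\alpha_y=(1+\tfrac12y_1^2\lambda^2+y_1y_2\lambda^3)+(y_1\lambda+y_2\lambda^2+y_3\lambda^3)\in\R[\lambda]/(\lambda^4).$$
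Every unit is a scalar multiple of a unique $\alpha_y$, and $\alpha_y^{-1}=\alpha_{-y}$. Write $U_k$ for the coefficient of $\lambda^k$ in $U$, and put $\kappa(U,V)=\max(|U_3|,|V_3|)$. Let $R(y)$ and $\kappa(y)$ be the values of $\Res$ and $\kappa$ at the pair $(r\alpha_y,r\alpha_{-y})$.

\begin{lemma}\label{geom}
Let $r$ be a cubic in $\lambda$ sufficiently close to $1$. The following hold uniformly for $|y|\asymp1$.

(i) The gradient of $R$ vanishes on $\{R=0\}$ only along a smooth curve $\mathcal K$. Near $\mathcal K$ we have $\kappa\asymp1$ and $|\Res(U,V)|\asymp|V(\rho)|^2$, where $\rho$ is a simple non-real root of $U$. Moreover $|V(\rho)|\asymp\operatorname{dist}(y,\mathcal K)$.

(ii) The functions $U_3$ and $V_3$ have independent gradients along $\{\kappa=0\}$.

Consequently $\vol\{|R|\le u,\ \kappa\le u'\}\ll uu'$.
\end{lemma}

\begin{proof}
Take $r=1$ first. Let $\rho_1,\rho_2,\rho_3$ be the roots of $\rho^3+y_1^2\rho/2+y_1y_2$. Then
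$$\pm\tfrac18R=\prod_i(y_3+y_2\rho_i+y_1\rho_i^2)=y_3(y_3-\tfrac12y_1^3)^2+\tfrac72y_1^2y_2^2y_3+\tfrac12y_1^5y_2^2-y_1y_2^4.$$
If $y_1y_2\neq0$, then only one root $\rho_1$ is real, and $y_2\ne y_1\rho_1$. So two of the three factors are non-real, and the real zero in $y_3$ is simple. If $y_1=0=R$, then $\partial R/\partial y_1\neq0$. If $y_2=0$, the only singular zeros have $y_3=y_1^3/2$. There the Hessian in $(y_2,y_3)$ is definite, and $U,V=(1\pm y_1\lambda)(1+y_1^2\lambda^2/2)$. So $R$ is locally a unit times $|V(\rho)|^2$, and $y\mapsto V(\rho)\in\mathbb C$ is a submersion. For (ii), note that $U_3,V_3=y_1y_2\pm y_3$.

All these conditions persist under small perturbations of $r$. The volume bound follows in local coordinates, since along $\{\kappa=0\}$ the gradient of $R$ is independent of that of $U_3$ or of $V_3$.
\end{proof}

Let $\T(\varrho';\eta_0,\vartheta)$ consist of the pairs in $\T(\varrho')$ with $|y|\ll\eta_0$ and $|\Res(U,V)|\ll\vartheta$. Here $U/r$ is a multiple of $\alpha_y$, we take $\lambda=x/K$, and $U,V$ are divided by $r(0)$.

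\begin{lemma}\label{countA}
In Case A, let $N=\mathcal C^{1/2}T^{O(\epsilon)}$ and $\varrho'\ge\varrho$. Suppose that $\m_1=\m\varrho'/\varrho\le T^{1/2500}$. Then
$$\M(\T(\varrho';\eta_0,\vartheta))\ll T^\epsilon\big(\m_1+\m_1^3\min(\eta_0^6,\vartheta^{1/4})\big).$$
\end{lemma}

\begin{proof}
The bound \eqref{deg} is $O(T^\epsilon)$, since $\vol(\varrho'\Y)\asymp\m_1^3K^6$. Split dyadically according to $|y|\asymp\eta$, with $\eta\ge CK/T_0$. The lowest range includes all smaller $|y|$.

In each range we rescale: put $\lambda=\eta x/K$, and divide $r,U,V$ by $r(0)$. This multiplies the resultant by $\eta^{-9}$. Now $r$ is close to $1$, with leading coefficient $\pm1/X$, where $X=|t_1t_2t_3|\eta^3/K^3$. We have $e_3=0$ and $e_k\ll\varrho'\eta^{-k}$. Thus, with $\varrho_1=\varrho'\eta^{-2}=\m_1\eta/X$,
$$U=\mu r\alpha_y,\qquad V=\mu^{-1}r\alpha_{-y}+O(\varrho_1),\qquad\mu\asymp1,\qquad\kappa(U,V)\gg1/X.$$
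Use the basis $\lambda,\lambda^2,\lambda^3$ of $\R[\lambda]/(r)$ for $\mathbf a$ and $\mathbf b$. A product of boxes of total volume $V_0$ costs $1+X^4V_0$. In particular the lowest range costs $O(X^4\log T)$, and there $X^4\ll(T/T_0)^8\le\m$.

In the other ranges $|y|\asymp1$, so $U$ and $V$ are uniformly independent. Split dyadically according to $\kappa(U,V)\asymp\kappa$. Since $s\,\partial e/\partial s=\pm X(U_3V-V_3U)$, the choice $\mathcal Z=\{0\}$ gives
\begin{equation}\label{one}
\mathcal I\ll\varrho_1/(X\kappa).
\end{equation}
This disposes of three cases.

(a) If $X\le T^{1/25}$, a single box suffices. The cost is $O(X^4\varrho_1)=O(\m_1X^3\eta)=O(\m_1)$.

From now on $X>T^{1/25}$, so that $\m_1\le X^{1/100}$. Put $d=X^{-3/5}$.

(b) If $\kappa\le X^{-7/10}$, put $d'=(X^2\kappa)^{-1/2}\gg\kappa+\varrho_1$. By Lemma \ref{geom}(ii), the pairs $(y,\mu)$ lie in $O(d'^{-2})$ cubes of side $d'$. For each cube, $\mathbf a$ and $\mathbf b$ lie in boxes of sides $O(d'),O(d'),O(\kappa)$. The cost is $O(d'^{-2}\varrho_1/(X\kappa))=O(\m_1)$.

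(c) If $y$ is within $O(d)$ of $\mathcal K$, the same argument with cubes of side $d$ gives the cost $O(d^4X^3\varrho_1)=O(\m_1)$.

Cover the remaining $(y,\mu)$ by cubes of side $d$. Write $z=1+\zeta_1'\lambda^{-1}+\zeta_2'\lambda^{-2}$, where $\zeta_k'=\eta^k\zeta_k$, and let $|\zeta_k'|\le c\min(d,\eta^k)$. The reciprocal of the area of this box is $O(d^{-2}(1+d\eta^{-3}))$. For each cube, $(\mathbf a,\mathbf b)$ lies in a cube of side $O(d)$.

Put $\zeta_3'=X\log|s|$. Up to a factor $1+O(d)$, the matrix $\partial e/\partial\zeta'$ is a matrix $J(U,V)$ of bounded bilinear forms, with last column $\pm(U_3V-V_3U)$. By \eqref{jac}, $\det J=\pm\Res(U,V)$. Indeed, making $r$ monic contributes $X^3$, multiplication by $\lambda^{-2}$ contributes $X^{-2}$, and the variable $\zeta_3'$ contributes $X^{-1}$.

(d) Suppose that $R\ll d$ on the cube. Then $|\nabla R|\gg1$, unless we are near $\mathcal K$, in which case we use (e) instead. So some minor of $J$ of order two is $\gg1$. Given $\mathbf a$ and $\mathbf b$, the conditions on $U_0$ and $V_0$ confine $\zeta_3'$ to a set of measure $O(d/\kappa)$. Hence
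$$\mathcal I\ll X^{-1}d^{-2}\eta^{-3}\cdot\varrho'^2\eta^{-3}\,d/\kappa.$$
There are $O((\kappa+d)d^{-3})$ such cubes. Their total cost is $O(\m_1^2X(d^2+d^3/\kappa))=O(1)$.

(e) On each remaining cube, $|\Res(U,V)|\asymp|R|$ has constant order of magnitude. Near $\mathcal K$ this follows from Lemma \ref{geom}(i), as $\varrho_1\le d$. Hence
$$\mathcal I\ll X^{-1}d^{-2}(1+d\eta^{-3})\,\varrho'^3\eta^{-3}/|R|.$$
Moreover $(\mathbf a,\mathbf b)$ lies in a thin slab. To see this, write $U=z\mathbf a+sr$ and $V=z^{-1}\mathbf b+s'r$ with $s,s'$ independent, and linearize $(e_0,\dots,e_3)$ on the cube. The determinant with respect to $\zeta_1',\zeta_2',s,s'$ is $\pm\det J$. So some unit linear combination of the $e_k$ has derivatives $O(|R|^{1/4})$ in these four variables. If $R$ is small, its gradient in $\mathbf a$ is $\gg1$, because multiplication by $V/r$ is boundedly invertible. So the slab has thickness $O(d|R|^{1/4}+d^2+\varrho_1)$.

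Covering the slab by cubes of side $X^{-2/3}$ costs $O(X^4d^6(|R|^{1/4}+X^{-1/15}))$. Summing over the cubes of side $d$, we get the cost
$$\ll\m_1^3(\eta^6+d)\int_{d^2\ll|R|\ll\vartheta\eta^{-9}}\frac{|R|^{1/4}+X^{-1/15}}{|R|}\,dy\ll1+\m_1^3\min(\eta^6,\vartheta^{1/4}),$$
by Lemma \ref{geom}. Since $\eta\ll\eta_0$, the lemma follows.
\end{proof}

\section{Cancellation in the off-diagonal terms}
In this section we are in Case A, and $\lambda=x/K$. Identify $\mathfrak g$ with $\R[x_1,x_2]/(x_1^4,x_2^4)$, where $Z$ acts on $E$ by $(ZU)(x_1)=[x_2^3]\,Z(x_1,x_2)U(x_2)$. Brackets denote extraction of a coefficient. The form
$$\omega(Z,Z')=\varrho^2\tau([Z,Z'])=[x_1^3x_2^3]\,(x_1-x_2)Z(x_1,x_2)Z'(x_2,x_1)$$
makes $\mathbf V=\mathfrak g/E$ a symplectic space of dimension $12$, independent of $T$. We identify $\mathbf V$ with a fixed complement of $E$. A unit $\alpha\in E$ acts by conjugation, that is, by multiplication by $\alpha(x_1)/\alpha(x_2)$.

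We have $Y_1U=(U-U_0r/r(0))/\lambda$ and $Y_k=Y_1^k$. So the span of $\mathfrak z$ is an isotropic subspace within $O(K/T_0)$ of
$$\x_0=\Big\{\frac{g(x_1)-g(x_2)}{x_1-x_2}:\deg g\le3\Big\}.$$
Its orthogonal complement is the image of $\mathfrak h$. Likewise $\x_0^\perp$ is the space of polynomials of degree at most two in each variable.

\subsection{Sheets and their holonomy}
A \emph{sheet} is an affine subspace $\Sigma=s+\x^\perp$ of $\mathbf V$, where $\x$ is isotropic of dimension $3$. The quotient $\bar\Sigma=\Sigma/\x$ is an affine symplectic space of dimension $6$. Two sheets are \emph{transversal} if $\omega$ pairs $\x$ and $\x'$ perfectly. In that case $\bar\Sigma\cong\Sigma\cap\Sigma'\cong\bar\Sigma'$. Composing these isomorphisms along a path of sheets gives its \emph{holonomy}.

The \emph{model sheets} are $\alpha^{-1}(s+\x_0^\perp)\alpha$, where $\alpha\in1+\lambda E$ and $s$ lies in a fixed complement of $\x_0^\perp$. They have the parameter $\mathbf p=(\log\alpha,s)\in\R^6$. Their quotients are identified with $\x_0^\perp/\x_0$, so holonomies lie in $\mathsf G$. In the limit $r=1$, the matrix $J(\alpha,\alpha^{-1})$ is the matrix of $\omega$ on $\x_0\times\alpha\x_0\alpha^{-1}$, up to signs and order. Therefore
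\begin{equation}\label{detw}
\det\omega|_{\x_0\times\alpha\x_0\alpha^{-1}}=\pm\Res(\alpha,\alpha^{-1}).
\end{equation}

\begin{lemma}\label{hol}
For some $l$ there is a path $\mathbf p_0,\dots,\mathbf p_l$ of model sheets at which the holonomy has surjective differential with respect to $\mathbf p_1,\dots,\mathbf p_{l-1}$.
\end{lemma}

\begin{proof}
Consider loops based at $\Sigma_0=\x_0^\perp$. Choose one for which the image $\mathfrak k\subset\mathrm{Lie}\,\mathsf G$ of the differential has maximal dimension. Following it by its reverse, we may assume that its holonomy is trivial. By concatenation and maximality, $\mathfrak k$ contains the image for every loop, and is stable under all holonomies. Differentiating, we see that $\mathfrak k$ is a Lie algebra. We regard its elements as polynomials of degree at most two on $\bar\Sigma_0$, modulo constants.

Let $\mathcal H$ be a linear function on $\mathbf V$, or one of the forms $\mathcal H_g(Z)=\omega([g,Z],Z)$ with $g\in E$. Its Hamiltonian flow permutes the model sheets. Move the middle sheet of the loop $\Sigma_0,\Sigma',\Sigma_0,\Sigma'',\Sigma_0$ by this flow. Passing through $\Sigma'$ projects the Hamiltonian vector field along $\x_0+\x'$ onto $\Sigma_0\cap\Sigma'$. This projection is the Hamiltonian field of the restriction of $\mathcal H$. Hence
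\begin{equation}\label{ham}
\mathcal H|_{\Sigma_0\cap\Sigma'}-\mathcal H|_{\Sigma_0\cap\Sigma''}\in\mathfrak k.
\end{equation}

We let $\Sigma'$ degenerate. For non-zero reals $u,t$ put
$$P_t=1+u(1+t)\lambda+u^2b(t)\lambda^2,\qquad b(t)=\tfrac12(t^2+t+2-2/t).$$
Then $P_tP_{-t}=(1-u\lambda)^{-2}$ in $E$. So $\alpha=(1-u\lambda)P_t$ has inverse $(1-u\lambda)P_{-t}$. These two cubics share a real root. By Lemma \ref{geom}(i), the pairing in \eqref{detw} has corank one.

Its kernel in $\alpha\x_0\alpha^{-1}$ is spanned by $Y'=P_t(x_1)P_{-t}(x_2)$. Indeed $Y'\in\x_0^\perp$, and with $g=(1-u\lambda)^{-1}$ we have
$$u(x_1-x_2)Y'=\alpha(x_1)\alpha(x_2)^{-1}(g(x_1)-g(x_2)).$$
Let $Y=c_0+c_1(x_1+x_2)+c_2(x_1^2+x_1x_2+x_2^2)$ span its kernel in $\x_0$. If $b(t)\ne0$, then the last column of $J$ is non-zero, so $(c_1,c_2)\neq0$. We compute
$$\mathcal H_\lambda(Y)=-2c_2^2,\qquad\mathcal H_{\lambda^3}(Y)=-2c_1^2-4c_0c_2,$$
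and these do not both vanish.

Let $\Sigma'$ tend to $\alpha\Sigma_0\alpha^{-1}$ through transversal sheets containing $0$. By Cramer's rule, the map $\bar\Sigma_0\to\Sigma_0\cap\Sigma'$, multiplied by the determinant \eqref{detw}, tends to a non-zero multiple of $Z\mapsto\omega(Z,Y')Y$. Taking limits in \eqref{ham}, we find that $\omega(\cdot,Y')$ and $\omega(\cdot,Y')^2$ lie in $\mathfrak k$.

The vectors $Y'$ span $\x_0^\perp$. Indeed, varying $u$ separates their homogeneous parts. In degree one, the coefficients $1\pm t$ are independent. In degree two, so are $b(t)$, $b(-t)$ and $1-t^2$. In degree three it suffices that $2(1-t)b(t)=4-t-t^3-2/t$ is neither even nor odd.

So two generic vectors $Y_1',Y_2'$ of this family are not orthogonal. Taking a Poisson bracket gives $\omega(\cdot,Y_1')\,\omega(\cdot,Y_2')\in\mathfrak k$. These products span all quadratic forms. Hence $\mathfrak k=\mathrm{Lie}\,\mathsf G$.
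\end{proof}

\subsection{A large sieve inequality}
On functions on $\mathbf V$, put $\nabla_Y=\partial_Y+\frac i2\omega(Y,\cdot)$. For a sheet $\Sigma=s+\x^\perp$, let $L^2_\Sigma$ be the space of functions $F$ with $\nabla_YF=i\omega(Y,s)F$ for $Y\in\x$, and $|F|\in L^2(\mathbf V/\x)$. The operators $\nabla_Y$ with $Y\in\x^\perp$ generate on $L^2_\Sigma$ a multiple of the Schr\"odinger representation attached to $\bar\Sigma$. The operators $\partial_Y-\frac i2\omega(Y,\cdot)$, $Y\in\mathbf V$, generate its commutant.

For transversal sheets, decompose $\mathbf V=(\x\oplus\x')\oplus(\x\oplus\x')^\perp$. The Fourier transform between $\x$ and $\x'$ gives a unitary map $\mathcal U:L^2_\Sigma\to L^2_{\Sigma'}$. For functions compactly supported modulo $\x$ and $\x'$,
\begin{equation}\label{pair}
\int_{\mathbf V}F\,\overline{F'}=c\,\big|\det\omega|_{\x\times\x'}\big|^{-1/2}\langle\mathcal UF,F'\rangle.
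\end{equation}
This map intertwines both families of operators. By the Stone--von Neumann theorem, the composite of such maps along a path is, up to a scalar, the Weil operator of the holonomy tensored with an identity.

\begin{lemma}\label{sieve}
There are absolute constants $\beta,c_1>0$ with the following property. Let $\eta$ be small, $M=\eta^{-4}$, and $|I|\le\mathsf n$. For $i\in I$, let $M^{-1}\Sigma_i$ and $M^{-1}\Sigma_i'$ be sheets within $O(\eta)$ of a model sheet with parameter $\mathbf p_i\ll1$. Suppose that each cube of side $\eta$ contains $O(\eta^{6-\beta}\mathsf n)$ of the $\mathbf p_i$. Let $F_i\in L^2_{\Sigma_i}$ and $F_i'\in L^2_{\Sigma_i'}$ have norms $O(a_i)$. Suppose that $\nabla_YF_i$ and $\nabla_Y\nabla_{Y'}F_i$ have norms $O(M^2a_i)$ for unit vectors $Y,Y'\in\x_i^\perp$. Then
$$\sum_{i,j}|\langle\mathcal UF_i,F_j'\rangle|\ll\eta^{c_1}\mathsf n\sum_ia_i^2,$$
where the sum is over transversal pairs.
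\end{lemma}

\begin{proof}
Let $\mathcal B$ be a matrix of operators $\mathsf n^{-1}c_{ij}\,\mathcal U$, with arbitrary $|c_{ij}|\le1$, and let $F=(F_i)$. We must bound $\|\mathcal BF\|$. Let $2q=kl+2$, with $k$ and $l$ as in Lemmas \ref{flat} and \ref{hol}. We have
$$\|\mathcal BF\|^{2q}\le\|F\|^{2q-2}\langle(\mathcal B^*\mathcal B)^qF,F\rangle.$$
Give each index the mass $1/\mathsf n$. It suffices to show, for all $i$ and $i'$, that the average of $|\langle\mathcal U_{\mathrm{path}}F_i,F_{i'}\rangle|$ over paths of length $2q$ from $i$ to $i'$ is $O(\eta^ca_ia_{i'})$.

Divide a path into a first step, $k$ blocks of length $l$, and a last step. We compute holonomies after scaling by $M^{-1}$. By Lemma \ref{hol}, there is a non-zero polynomial $P$ in the parameters of a block with the following property. Where $|P|\ge u$, the holonomy, its first two derivatives, and a right inverse of its differential in the inner variables are all $O(u^{-C})$. The set $|P|\le u$ has volume $O(u^c)$. So, by the hypothesis on cubes, the blocks with $|P|\le\eta^{C\beta}$ have mass $O(\eta^\beta)$, for a suitable $C$ and small $\beta$. We discard them. Using \eqref{detw}, we discard in the same way the first steps whose holonomy exceeds $\eta^{-O(\beta)}$.

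Fix the ends of the blocks. The holonomies of the blocks are then independent. By the implicit function theorem and the hypothesis on cubes, their distributions are $O(\beta)$-admissible. Let $\mu$ be their convolution. We need the $\mu$-average of
$$\Lambda(g)=|\langle\mathcal U_g\tilde F_i,\tilde F_{i'}\rangle|,$$
where $\mathcal U_g$ is the Weil operator, and the tildes denote transport along the first and last steps.

A unit vector of $\mathrm{Lie}\,\mathsf G$ acts on $\tilde F_i$ with norm $O(\eta^{-O(\beta)}M^3a_i)$. So replacing $\mu$ by $\mu_{\eta^{20}}$ changes the average by $O(\eta a_ia_{i'})$. The orthogonality relations for the Heisenberg group bound the integral of $\Lambda^2$ over any coset of $\R^6$ by $O(M^{-6}a_i^2a_{i'}^2)$. The linear parts lie in a set of volume $\eta^{-O(k\beta)}$. By Cauchy's inequality and Lemma \ref{flat}, the smoothed average is $O(\eta^{-1-O(k\beta)}M^{-3}a_ia_{i'})$. This suffices if $\beta$ is small.
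\end{proof}

\subsection{Final estimate for $\Theta$}
\begin{lemma}\label{theta}
There is an absolute constant $c_2>0$ such that, in Case A and for $N=\mathcal C^{1/2}T^{O(\epsilon)}$,
$$\|\Theta\|^2\ll T^\epsilon\mathbf v\,(\m+\m^3T^{-c_2}).$$
\end{lemma}

\begin{proof}
Put $\eta=T^{-10^{-5}}$, $M=\eta^{-4}$ and $\vartheta=\eta^{c_3}$, where $c_3=\min(c_1,\beta/2,1)$. Let $\chi_0\ge0$ be a smooth function of integral $1$, supported in the unit ball of $\mathbf V$. By the invariance of Haar measure,
\begin{equation}\label{local}
\|\Theta\|^2=\int_{\Gamma\backslash G}M^{-12}\sum_{i,j\in I}\int_{\mathbf V}\chi_0(Z/M)f_i(Z)\overline{f_j(Z)}\,dZ\,dg,
\end{equation}
where $f_i(Z)=e^{-i\varrho\tau(Z)}\Theta_0(\gamma_ige^{\varrho Z})$. Here $I=I(g)$ indexes the cosets $\gamma_i$ for which
$$a_i^2=M^{-3}\int_{|Z|\le CM}\Theta^*(\gamma_ige^{\varrho Z})^2\,dZ$$
is non-zero. Put $\mathsf n=|I|$. By the inverse function theorem, we may write
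$$\gamma_ig=h_ie^{-\varrho s_i}\alpha_i,$$
where $h_i\in H$, $\alpha_i\in E$ is near $1$, and $s_i\ll M$ lies in the complement of $\x_0^\perp$. Let $\Sigma_i=\alpha_i^{-1}(s_i+\mathfrak z^\perp)\alpha_i$. Then $M^{-1}\Sigma_i$ is within $O(\eta)$ of the model sheet with parameter $\mathbf p_i=(\log(\alpha_i/\alpha_i(0)),s_i/M)$.

\emph{Step 1: nearly degenerate pairs.} Consider the pairs for which $\omega$ has determinant at most $\vartheta$ in absolute value on $\x_i\times\x_j$. They include the diagonal. We bound them in absolute value. By \eqref{detw}, \eqref{schur} and Lemma \ref{countA}, they contribute
$$\ll\mathbf v\,\M(\T(\varrho;1,\vartheta))\ll T^\epsilon\mathbf v(\m+\m^3\vartheta^{1/4}).$$

\emph{Step 2: the number of sheets.} Partition $\R^6$ into cells of sides $\eta,\eta^2,\eta^3$ in the coefficients of $\log\alpha$, and $\eta$ in the other coordinates. Let $\mathsf n_i$ be the number of $j$ with $\mathbf p_j$ in the cell of $\mathbf p_i$.

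If $\gamma_ige^{\varrho Z}\in h\Omega$ with $Z\ll M$, then $h=h_ik$ with $k=1+O(M\varrho)$, and
$$h^{-1}\gamma_i\gamma_j^{-1}H=k^{-1}e^{-\varrho s_i}\alpha_i\alpha_j^{-1}e^{\varrho s_j}k\,H.$$
This lies in $\T(M\varrho)$. If $i$ and $j$ belong to the same cell, the product on the right is $\alpha_i\alpha_j^{-1}(1+O(M\eta\varrho))$, so it lies in $\T(M\eta\varrho;\eta,1)$. Apply \eqref{schur} for each $Z$, and then Lemma \ref{countA}. Since $M\eta=M^3\eta^9$, we get
\begin{equation}\label{num}
M^{-12}\int\mathsf n\sum_ia_i^2\,dg\ll T^\epsilon\mathbf v\m^3,\qquad M^{-12}\int\sum_i\mathsf n_ia_i^2\,dg\ll T^\epsilon\mathbf v\m^3\eta^9.
\end{equation}

\emph{Step 3: linearization.} Let $Y\in\mathfrak z$, and put $Y'=\alpha_i^{-1}Y\alpha_i$ and $s'=\alpha_i^{-1}s_i\alpha_i$. We claim that, for $Z\ll M$,
\begin{equation}\label{lin}
\nabla_{Y'}f_i(Z)=i\omega(Y',s')f_i(Z)+O\big(M^2\varrho\,\Theta^*(\gamma_ige^{\varrho Z})\big).
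\end{equation}
Differentiate $\Theta_0$ on the left along $\varrho h_iYh_i^{-1}$. At a point $h_ik$ as above, this differentiates $\Psi_N$ on the right along $\varrho k^{-1}Yk$. We have $k^{-1}Yk-Y\ll M\varrho$. Also $\tau(k^{-1}Yk-Y)\ll M^2$, because $Y$ commutes with $A$. So the derivative is $i\varrho\tau(Y)\Theta_0+O(M^2\varrho\Theta^*)$.

On the other hand, it is the derivative along the curve $\gamma_ige^{t\varrho Y''}e^{\varrho Z}$, where $Y''=e^{\varrho s'}Y'e^{-\varrho s'}$. To first order in $t$,
$$e^{t\varrho Y''}e^{\varrho Z}=e^{\varrho(Z+tY'')}\exp\big(\tfrac t2\varrho^2[Y'',Z]+O(tM^2\varrho^3)\big).$$
Moreover $\varrho\tau(Y-Y'')=\omega(Y',s')+O(M^2\varrho)$. Finally, the derivatives of $f_i$ along $Y''-Y'$, and along bounded elements of $E$, are $O(M^2\varrho\Theta^*)$. This proves \eqref{lin}.

Choose a smooth function $\chi_i$ of size $M^{-3}$, varying on the scale $M$ and supported in $|Z|\le CM$, such that $\int_{\x_i}\chi_i(Z+Y)\,dY=1$ for $|Z|\le M$. Put
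$$F_i=\int_{\x_i}e^{-i\omega(Y,s')}\exp(\nabla_Y)(\chi_if_i)\,dY\in L^2_{\Sigma_i}.$$
By Cauchy's inequality, $F_i$ satisfies the norm bounds of Lemma \ref{sieve}. Integrating \eqref{lin}, we see that $F_i-f_i$ has $L^2$-norm $O(M^5\varrho a_i)$ on $|Z|\le M$. So, by \eqref{num}, we may replace $f_i,f_j$ by $F_i,F_j$ in the remaining terms of \eqref{local}, with a total error $O(T^\epsilon\mathbf v\m^3M^{10}\varrho)$.

\emph{Step 4: the transversal pairs.} Expand $\chi_0(Z/M)$ into characters $e^{i\omega(\xi,Z)}$. The Fourier transform has bounded $L^1$-norm and is negligible for $|\xi|\ge1$. We absorb the character into $F_j$, which translates $\Sigma_j$ by $\pm\xi$. By \eqref{pair}, it remains to estimate
$$\vartheta^{-1/2}M^{-12}\int\sum_{i,j}|\langle\mathcal UF_i,F_j'\rangle|\,dg.$$
Call $i$ \emph{heavy} if $\mathsf n_i>\eta^{9-\beta}\mathsf n$. The pairs with a heavy index contribute to the inner sum
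$$\ll\Big(\eta^{\beta-9}\sum_i\mathsf n_ia_i^2\Big)^{1/2}\Big(\mathsf n\sum_ja_j^2\Big)^{1/2}.$$
A cube of side $\eta$ meets $O(\eta^{-3})$ cells, so Lemma \ref{sieve} applies to the other indices. By \eqref{num}, the total is
$$\ll T^\epsilon\mathbf v\m^3\vartheta^{-1/2}(\eta^{\beta/2}+\eta^{c_1})\ll T^\epsilon\mathbf v\m^3\vartheta^{1/2}.\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}
\subsection{Proof of Theorem \ref{th2}}
We use Case B. By the approximate functional equation \cite[Theorem 5.3]{IK}, it suffices to bound $S(N)$ for $N\le T^{3+\epsilon}$. For $N\le\mathcal F$, the Rankin--Selberg bound gives $|S(N)|^2\ll T^\epsilon\mathcal F$. For larger $N$, the same bound follows from \eqref{cauchy}, \eqref{schur} and Lemma \ref{countB}. Since $\mathcal F=T^2\max(T^{1/2},|t_2-t_3|)$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{th1}}
We use Case A. Lemma \ref{theta} covers only lengths close to the conductor $\mathcal Q\asymp\mathcal C^{1/2}$ of $\mathcal L$. We reduce to such lengths by multiplying a partial sum by its dual. Put
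$$\mathcal G(y)=\frac1{2\pi i}\int_{(0)}\mathcal L(z)e^{z^2}y^z\,dz.$$
Then $\mathcal L(0)=\int_0^\infty\mathcal G(y)\,dy/y$. Shifting the contour gives $\mathcal G(y)\ll T^\epsilon\min(y,\mathcal Q/y)^{1/2+\epsilon}$. So we need only consider $1\le y\le\mathcal Q$.

Normalize $\mathcal Q$ so that the functional equation and Stirling's formula give
$$\mathcal L(iu)=\varepsilon_0\mathcal Q^{-iu}\,\overline{\mathcal L(iu)}\,\big(1+O((1+u^2)/T_0)\big),\qquad|\varepsilon_0|=1.$$
By the convexity bound, it follows that
$$|\mathcal G(y)|^2=|\mathcal G(y)\mathcal G(\mathcal Q/y)|+O(T^{3+\epsilon}/T_0).$$
In the double integral for this product, use the variables $z\pm is$. We obtain
$$y\frac d{dy}\big(\mathcal G(y)\mathcal G(\mathcal Q/y)\big)=c\sum_k\frac{a(k)}{\sqrt k}\exp\Big(-\frac18\log^2\frac k{\mathcal Q}\Big)+O(1),$$
where $a(k)$ is given by \eqref{ak} with $t=y^2/\mathcal Q$. Up to a negligible error, the sum splits into $O(\log T)$ sums $S(N)$ with $N=\mathcal QT^{O(\epsilon)}$. We apply \eqref{cauchy} and Lemma \ref{theta}, and integrate from $y=1$. This gives
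$$|L(\phi\times f,1/2)|^4=|\mathcal L(0)|^4\ll T^\epsilon\big(K^6(\m+\m^3T^{-c_2})+T^6/T_0^2\big).$$

Choose $\m=T^b$ with $b=\min(c_2/2,10^{-4})$. This is allowed in \eqref{Kdef} as soon as $T_0\ge T^{1-b/8}$. Since $K^6\le T^{36/7}\m^{-12/7}$, the right side is $O(T^{36/7-5b/7+\epsilon})$. Hence Theorem \ref{th1} holds with $\delta=b/8$. \qed

\end{document}
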